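# Transcendental categorical entropy on a K3 surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an autoequivalence $\Phi$ of the derived category of a projective K3 surface such that $e^{h_0(\Phi)}$ is transcendental, where $h_t$ is the categorical entropy. This answers the algebraicity question of Dimitrov, Haiden, Katzarkov and Kontsevich negatively at $t=0$. In fact $e^t$ and $e^{h_t(\Phi)}$ are never both algebraic. We deduce that there is a smooth and proper dg category with a full exceptional collection whose Serre functor has transcendental growth rate and whose upper Serre dimension is transcendental. This disproves the rationality conjecture of Elagin and Lunts.

## 1. Introduction

Dimitrov, Haiden, Katzarkov and Kontsevich [DHKK] attach an entropy function $h_t(\Phi)$ to an exact endofunctor $\Phi$ of a triangulated category with a split generator. The number $e^{h_0(\Phi)}$ is the growth rate of the number of cones needed to build $\Phi^nG$ from a generator $G$.

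In the standard computations this number is algebraic. For the Frobenius pushforward of a $d$-dimensional $F$-finite local ring with residue field $k$, Matsui and Takahashi [MT] showed that it is the integer $p^d[k:k^p]$. For pullback by a surjective endomorphism of a smooth projective variety, it is the spectral radius of an integer matrix [KT].

It is asked in [DHKK, §4.1] whether entropy is algebraic in general for smooth and proper categories. This algebraicity conjecture appears in the literature in two forms.

* **(N)** The number $e^{h_0(\Phi)}$ is an algebraic integer (see, e.g., [SM, §3.1]).
* **(C)** The set $\{(e^t,e^{h_t(\Phi)}):t\in\mathbb R\}$ lies on an algebraic curve over $\mathbb Q$.

Elagin and Lunts [EL, §1] conjectured in a similar spirit that the upper and lower Serre dimensions of a smooth and proper dg algebra are rational.

**Previous results.** Statement (N) holds for all autoequivalences of curves (Kikuta [Kik]) and of abelian varieties (Yoshida [Yo], Fan [F2]). In these cases $e^{h_0}$ equals the spectral radius on the numerical Grothendieck group. This equality fails on some Calabi–Yau manifolds (Fan [F1]) and K3 surfaces (Ouchi [Ou]), but the entropies computed in [F1] are still algebraic in the above sense.

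The strongest negative result is due to Fan [F2], who disproved (C). He found autoequivalences of abelian varieties with $h_t=\log\rho+\tau t$ and $\tau$ transcendental. There $\rho$ is an algebraic integer, so (N) holds in those examples. To my knowledge, (N) and the rationality of Serre dimensions have remained open.

**New results.** We work over $\mathbb C$. Define $\lambda>1$ and $0<\theta<\frac12$ by
$$\lambda+\lambda^{-1}=3+\sqrt5,\qquad 2\cos\pi\theta=3-\sqrt5 .$$
The algebraic number $\zeta=e^{i\pi\theta}$ is not a root of unity, because $\zeta+\zeta^{-1}$ has a conjugate larger than $2$. So $\theta$ is irrational, and hence transcendental by the Gelfond–Schneider theorem. For $n\ge1$ put
$$d_n=\frac{\lambda^n-\lambda^{-n}}{\lambda-\lambda^{-1}}\cdot\frac{\zeta^n-\zeta^{-n}}{\zeta-\zeta^{-1}},\qquad \ell_n=\frac{5+3(-1)^n}{2},\qquad a_n=(-1)^{\lfloor n\theta\rfloor}\,\frac{d_n+\ell_n}{2}. \tag{1}$$
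We will see that the $a_n$ are nonnegative integers. They begin $1,4,5,70,137,1300,8485,286$.

**Theorem A.** *Let $E$ be any elliptic curve and let $X$ be the Kummer K3 surface of $E\times E$. There is an autoequivalence $\Phi$ of $D^b(X)$ with the following properties.*

1. *For every $t\in\mathbb R$, the entropy $h_t(\Phi)$ is the unique real solution $h$ of*
$$\sum_{n\ge1}a_n\,e^{-nh-\lceil n\theta\rceil t}=1 .$$
2. *If $e^t$ is algebraic, then $e^{h_t(\Phi)}$ is transcendental. In particular, $e^{h_0(\Phi)}$ is transcendental.*

Thus $e^{h_0(\Phi)}$ is not the spectral radius of any matrix with algebraic entries. The Gromov–Yomdin formula proposed in [KT] therefore cannot be repaired by replacing the numerical Grothendieck group with another lattice of finite rank.

By the Künneth formula and (2) below, $\Phi\boxtimes\mathrm{id}$ on $X\times\mathbb P^{d-2}$ has the same entropy. So such autoequivalences exist in every dimension $d\ge2$. By [Kik] they do not exist on curves.

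The same phenomenon occurs for invariants of the category itself.

**Theorem B.** *There is a smooth and proper dg category $\mathcal A$ such that $\operatorname{Perf}\mathcal A$ has a full exceptional collection of length $100$ and its Serre functor $\mathbb S$ satisfies*
$$h_t(\mathbb S)=4h_t(\Phi)+5t\qquad(t\in\mathbb R).$$
*The number $e^{h_0(\mathbb S)}$ is transcendental. The upper Serre dimension of $\operatorname{Perf}\mathcal A$ is the transcendental number $5-4\theta$.*

**Method and credit.** We compose a spherical twist with an autoequivalence that has one hyperbolic and one elliptic direction. Fan used autoequivalences of this mixed type in [F2]. He also showed in [F1] that composing a spherical twist with a line bundle leads to a power series equation for the entropy. Here the cohomological degrees follow an irrational rotation, and Lemma 1 shows that there is nevertheless no cancellation.

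The strategy of applying the Subspace Theorem to such an equation comes from the work of Bell, Diller and Jonsson on rational maps [BDJ]. Our series is a linear combination of Hecke–Mahler series at six points. Related transcendence results are in [BuL, LOW]; we prove the statement we need directly, in the manner of Corvaja and Zannier [CZ]. Theorem B uses Seidel's directed subcategories [Se] and Kim's comparison of the entropies of a twist and a cotwist [Kim].

## 2. Entropy and iterated twists

The complexity $\delta_t(G,Y)$ is the infimum of $\sum_i e^{n_it}$ over all ways of writing $Y$ as a summand of an iterated extension of $G[n_1],\dots,G[n_r]$. For a split generator $G$,
$$h_t(\Phi)=\lim_{n\to\infty}\tfrac1n\log\delta_t(G,\Phi^nG).$$
Complexity is subadditive on triangles and does not increase under exact functors. It satisfies $\delta_t(G,Z)\le\delta_t(G,Y)\delta_t(Y,Z)$. See [DHKK, §2.1] or [MT, §2].

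Put $P_t(Y,Z)=\sum_i\dim\operatorname{Hom}(Y,Z[i])\,e^{-it}$. In a smooth and proper category,
$$\limsup_{n\to\infty}\tfrac1n\log P_t(Y,\Phi^nZ)\le h_t(\Phi),\quad\text{with equality if $Y$ and $Z$ are split generators.}\tag{2}$$
The equality is proved in [DHKK, §2.3]; see also [F1, §2]. The inequality follows by adding a generator to $Y$ and to $Z$.

An object $V$ on a K3 surface is *spherical* if $\operatorname{Hom}^*(V,V)=\mathbb C\oplus\mathbb C[-2]$. Its twist
$$T_VZ=\operatorname{Cone}(\operatorname{Hom}^*(V,Z)\otimes V\to Z)$$
is an autoequivalence [ST]. For every autoequivalence $\Psi$ we have $\Psi T_V\cong T_{\Psi V}\Psi$.

Fix a dg enhancement, with morphism complexes $\hom(-,-)$. Let $V_1,\dots,V_r$ be spherical and let $Y,Z$ be any objects. For $I=\{i_1<\dots<i_k\}\subseteq\{1,\dots,r\}$ set
$$C_I=\hom(V_{i_k},Z)\otimes\hom(V_{i_{k-1}},V_{i_k})\otimes\cdots\otimes\hom(Y,V_{i_1})[k],$$
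with $C_\varnothing=\hom(Y,Z)$.

**Lemma 1.** *For all $i$,*
$$\dim\operatorname{Hom}^i(Y,T_{V_1}\cdots T_{V_r}Z)\le\sum_I\dim H^i(C_I).$$
*Equality holds if there are integers $e(I)$ such that $H^i(C_I)=0$ for $i\ne e(I)$, and $e(J)\le e(I)$ whenever $J\subseteq I$.*

*Proof.* On right dg modules, the twist $T_V$ is given by
$$N\longmapsto\operatorname{Cone}\big(N(V)\otimes\hom(-,V)\to N\big).$$
Apply this $r$ times to $\hom(-,Z)$ and evaluate at $Y$. The result is the bar complex $\bigoplus_IC_I$. Its differential is the internal differential of each $C_I$ plus the signed compositions of adjacent factors. So it maps $C_I$ into $\bigoplus_{J\subseteq I}C_J$.

Hence every family $\mathcal I$ of subsets that is closed under taking subsets defines a subcomplex $C_{\mathcal I}$. If $I$ is maximal in $\mathcal I$, there is an exact sequence
$$0\to C_{\mathcal I\setminus\{I\}}\to C_{\mathcal I}\to C_I\to0 .$$
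By induction, $\dim H^i(C_{\mathcal I})\le\sum_{I\in\mathcal I}\dim H^i(C_I)$.

Under the extra hypothesis, the only connecting map that could be nonzero starts at $H^{e(I)}(C_I)$. It factors through $H^{e(I)+1}(C_{\{J:J\subsetneq I\}})$. This group vanishes by the inequality just proved, since $e(J)\le e(I)$. So equality holds at every step. ∎

## 3. The autoequivalence and its entropy

### 3.1. Construction

Let $A=E\times E$, and let $\mathcal D$ be the bounded derived category of $\{\pm1\}$-equivariant coherent sheaves on $A$. Morphisms in $\mathcal D$ are the invariant morphisms in $D^b(A)$. The McKay correspondence [BKR] gives $D^b(X)\simeq\mathcal D$, and we identify the two categories.

We give every symmetric line bundle on an abelian variety the linearization that is trivial on the fibre at the origin. This convention is compatible with tensor products and with pullback by homomorphisms.

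Let $o\in E$ be the origin. Define $\pi_1,\pi_2:A\to E$ by $\pi_1(z_1,z_2)=z_1$ and $\pi_2(z_1,z_2)=z_1+z_2$. Put
$$\Theta=\mathcal O(o)\boxtimes\mathcal O(o),\qquad L=\pi_1^*\mathcal O(2o)\otimes\pi_2^*\mathcal O(2o).$$
Let $\mathcal P=(p_1+p_2)^*\Theta\otimes p_1^*\Theta^{-1}\otimes p_2^*\Theta^{-1}$ be the Poincaré bundle on $A\times A$. It defines a functor $\mathcal F=Rp_{2*}(\mathcal P\otimes p_1^*-)$ on $\mathcal D$.

By Mukai's theorem [Mu], the kernel of $\mathcal F^2$ is $\mathcal O_\Gamma[-2]$, where $\Gamma$ is the graph of $-1$. Its linearization differs from the standard one by a character of $\{\pm1\}$. Squaring removes the character, so
$$\mathcal F^4\cong[-4].\tag{3}$$
In particular $\mathcal F$ is an autoequivalence.

Let $S$ be the skyscraper sheaf at $0\in A$ with the trivial action. It is spherical, because $\operatorname{Hom}^*_{\mathcal D}(S,S)$ is the even part of the exterior algebra on the tangent space at $0$. Define
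$$\Psi=(L\otimes-)\circ\mathcal F,\qquad \Phi=\Psi\circ T_S .$$
With $S_j=\Psi^jS$ we have
$$\Phi^n\cong T_{S_1}T_{S_2}\cdots T_{S_n}\Psi^n.\tag{4}$$

### 3.2. The iterates of $\Psi$

We use two classical facts about a line bundle $\mathcal N$ on $E^g$. Represent $c_1(\mathcal N)$ by a Hermitian matrix, normalized so that $\mathcal O(o)^{\boxtimes g}$ has the identity matrix $\mathbf 1$.

* *Index theorem and Riemann–Roch* [BiL, Ch. 3]. If the matrix is nonsingular with $i$ negative eigenvalues, then $H^*(\mathcal N)$ is concentrated in degree $i$, and $\chi(\mathcal N)$ is the determinant.
* *Holomorphic Lefschetz formula* [AB]. If $\mathcal N$ is linearized and $-1$ acts by the sign $s(x)$ on the fibre at $x\in E^g[2]$, then $\sum_i(-1)^i\operatorname{tr}(-1\mid H^i(\mathcal N))=2^{-g}\sum_xs(x)$.

The matrices of $L$ and $\mathcal P$ are
$$M=\begin{pmatrix}4&2\\2&2\end{pmatrix},\qquad\begin{pmatrix}0&\mathbf 1\\\mathbf 1&0\end{pmatrix}.$$
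The eigenvalues of $M$ are $\mu_\pm=3\pm\sqrt5$.

The signs of $\mathcal O(o)$ are $+1$ at $o$ and $-1$ at the other three points of $E[2]$. So all signs of $L$ are $+1$. For $a,b\in E[2]$, the product $s(a+b)s(a)s(b)$ equals $-1$ exactly when $a,b$ are distinct and nonzero. This is a nondegenerate bilinear pairing on $E[2]$. Hence the signs of $\mathcal P$ form a nondegenerate bilinear pairing $\langle\ ,\ \rangle:A[2]\times A[2]\to\{\pm1\}$.

Write $(x_0,\dots,x_n)$ for points of $A^{n+1}$. Base change and the projection formula give, equivariantly,
$$\Psi^nY=Rp_{n*}(p_0^*Y\otimes\mathcal K_n),\qquad\mathcal K_n=\bigotimes_{j=1}^n\big(p_{j-1,j}^*\mathcal P\otimes p_j^*L\big).\tag{5}$$

**Proposition 2.** *For $n\ge1$, the space $\operatorname{Hom}^*_{\mathcal D}(S,\Psi^nS)$ is concentrated in degree $1+\lceil n\theta\rceil$ and has dimension $a_n$.*

*Proof.* By the Koszul resolution, $R\operatorname{Hom}_A(S,Y)$ is the derived fibre of $Y$ at $0$, shifted by $[-2]$ and tensored with the determinant of the tangent space. The involution acts trivially on this determinant. By (5), $\operatorname{Hom}^{i+2}_{\mathcal D}(S,\Psi^nS)$ is therefore the invariant part of $H^i(A^{n-1},\mathcal N_n)$, where $\mathcal N_n$ is the restriction of $\mathcal K_n$ to $x_0=x_n=0$.

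The matrix of $\mathcal N_n$ is block tridiagonal, with diagonal blocks $M$ and adjacent blocks $\mathbf 1$. Diagonalizing $M$ splits it into two tridiagonal matrices of size $n-1$, with diagonal entries $\mu=\mu_\pm$ and adjacent entries $1$. Such a matrix has eigenvalues $\mu-2\cos(\pi j/n)$ for $1\le j<n$. Its determinant is
$$\Delta_n(\mu)=\frac{w^n-w^{-n}}{w-w^{-1}},\qquad\text{where }\mu=w+w^{-1}.$$
For $\mu_+>2$ all eigenvalues are positive. For $\mu_-=2\cos\pi\theta$ none is zero, and the negative ones are those with $j<n\theta$. So $H^*(\mathcal N_n)$ is concentrated in degree $\lfloor n\theta\rfloor$, and $\chi(\mathcal N_n)=\Delta_n(\mu_+)\Delta_n(\mu_-)=d_n$.

The Lefschetz number of $-1$ on $\mathcal N_n$ is $g_{n-1}$, where
$$g_r=4^{-r}\sum_{x_1,\dots,x_r\in A[2]}\ \prod_{j=1}^{r-1}\langle x_j,x_{j+1}\rangle .$$
We have $g_0=1$ and $g_1=4$. For $r\ge2$, summing over $x_r$ forces $x_{r-1}=0$ and gives a factor $16$, so $g_r=g_{r-2}$. Thus $g_{n-1}=\ell_n$.

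The invariant part of $H^*(\mathcal N_n)$ therefore has Euler characteristic $(d_n+\ell_n)/2$, and hence dimension $a_n$. Finally, $\lfloor n\theta\rfloor+2=1+\lceil n\theta\rceil$. ∎

**Lemma 3.** $h_t(\Psi)\le\log\lambda-\theta t$.

*Proof.* The bundle $\Theta^3$ is very ample, so $G_\pm=\bigoplus_{j=1}^3\Theta^{\pm3j}$ are split generators of $D^b(A)$ [Or, Theorem 4]. Every equivariant object is a summand of the object induced from its underlying complex. Hence the tensor products of $G_\pm$ with the regular representation are split generators of $\mathcal D$. By (2) and (5), it suffices to estimate
$$\operatorname{Hom}^*_A(\Theta^{-a},\Psi^n\Theta^{b})=H^*(A^{n+1},\,p_0^*\Theta^b\otimes\mathcal K_n\otimes p_n^*\Theta^a)$$
for $a,b\in\{3,6,9\}$ and $n\ge2$.

The matrix of this bundle splits as $B(\mu_+)\oplus B(\mu_-)$. Here $B(\mu)$ is tridiagonal, with diagonal $(b,\mu,\dots,\mu,\mu+a)$ and adjacent entries $1$. The matrix $B(\mu_+)$ is strictly diagonally dominant, so its determinant is nonzero. The determinant of $B(\mu_-)$ is its Galois conjugate, so it is nonzero too. Moreover,
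$$\det B(\mu)=b(\mu+a)\Delta_n(\mu)-(b+\mu+a)\Delta_{n-1}(\mu)+\Delta_{n-2}(\mu).$$
This is $O(\lambda^n)$ for $\mu_+$ and $O(1)$ for $\mu_-$.

The matrix of $\mathcal N_n$ is obtained from the present one by deleting four rows and the corresponding columns. So their numbers of negative eigenvalues differ by at most $4$. The cohomology therefore has dimension $O(\lambda^n)$ and lies in degree $n\theta+O(1)$, which gives the bound. ∎

### 3.3. Proof of Theorem A(1)

Fix $t$, put $y=e^{-t}$, and define
$$f(x,y)=\sum_{n\ge1}a_nx^ny^{\lceil n\theta\rceil}.$$
By (1), $a_n\lambda^{-n}=\kappa|\sin\pi n\theta|+o(1)$ for a constant $\kappa>0$. This sequence is bounded and does not tend to zero. So $f(\cdot,y)$ has radius of convergence $r_y=(\lambda y^\theta)^{-1}$, and it increases from $0$ to $\infty$ on $[0,r_y)$. Let $x_*<r_y$ be the unique positive solution of $f(x_*,y)=1$. We must show that $h_t(\Phi)=-\log x_*$.

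*Lower bound.* By (4), $\Phi^{n-1}S_1=T_{S_1}\cdots T_{S_{n-1}}S_n$. Apply Lemma 1 with $Y=S$, $Z=S_n$ and $V_j=S_j$ for $0<j<n$.

A subset $I\subseteq\{1,\dots,n-1\}$ cuts $n$ into an ordered sum $n_1+\dots+n_k$ of $k=|I|+1$ positive integers. By Proposition 2, $H^*(C_I)$ has dimension $a_{n_1}\cdots a_{n_k}$ and lies in degree
$$e(I)=\sum_{j}(1+\lceil n_j\theta\rceil)-(k-1)=1+\sum_j\lceil n_j\theta\rceil .$$
Deleting an element of $I$ merges two adjacent parts. Since $\lceil u+v\rceil\le\lceil u\rceil+\lceil v\rceil$, this does not increase $e(I)$. So equality holds in Lemma 1, and
$$\sum_{n\ge1}P_t(S,\Phi^{n-1}S_1)\,x^n=y\sum_{k\ge1}f(x,y)^k .$$
The series diverges at $x=x_*$. By (2), $h_t(\Phi)\ge-\log x_*$.

*Upper bound.* Let $G$ be a split generator and let $0<x<x_*$. For objects $Y,Z$ put
$$W(Y,Z)=\sum_{n\ge0}P_t(Y,\Psi^nZ)\,x^n.$$
This is finite by (2) and Lemma 3, because $x<r_y$.

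Apply the inequality in Lemma 1 to $\operatorname{Hom}^*(G,T_{S_1}\cdots T_{S_n}\Psi^nG)$. For $I\neq\varnothing$, the two outer factors of $H^*(C_I)$ are $\operatorname{Hom}^*(G,\Psi^{i_1}S)$ and $\operatorname{Hom}^*(S,\Psi^{n-i_k}G)$. The inner factors are given by Proposition 2. Summing over $n$ and $I$ gives
$$\sum_{n\ge0}P_t(G,\Phi^nG)\,x^n\le W(G,G)+\frac{y^{-1}\,W(G,S)\,W(S,G)}{1-f(x,y)}<\infty .$$
By (2), $h_t(\Phi)\le-\log x$. Now let $x\to x_*$. ∎

We record three bounds for §5:
$$h_t(\Phi)>\log\lambda-\theta t,\qquad h_t(\Phi)>-t,\qquad h_t(\Phi)\le h_0(\Phi)-\theta t\ \text{ if }t\ge0.\tag{6}$$
The first says that $x_*<r_y$. The second holds because the first term $x_*y$ of $f(x_*,y)$ is less than $1$. The third follows from $\lceil n\theta\rceil\ge n\theta$.

## 4. Transcendence

Since $f(e^{-h_t(\Phi)},e^{-t})=1$, Theorem A(2) follows from the next result.

**Theorem 4.** *If $x,y$ are positive real algebraic numbers with $\lambda xy^\theta<1$, then $f(x,y)$ is transcendental.*

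### 4.1. A Diophantine lemma

Let $K\subset\mathbb C$ be a number field. Take the normalized absolute values $|\cdot|_v$ of $K$, which satisfy the product formula. Raise them all to one positive power so that the given embedding yields the usual modulus $|\cdot|$. Put
$$\operatorname{ht}\xi=\sum_v\log\max(1,|\xi|_v).$$
For $\xi\ne0$ we have $\operatorname{ht}\xi=\operatorname{ht}\xi^{-1}\ge-\log|\xi|$.

Let $\Sigma$ be a finite set of places containing the archimedean ones, and let $\mathcal O_\Sigma$ be the ring of $\Sigma$-integers. We use two standard theorems [BG, §§7.2 and 7.4].

**Subspace Theorem** (Schmidt, Schlickewei). Let $s\ge2$ and $\epsilon>0$. For each $v\in\Sigma$, let $\Lambda_{v,1},\dots,\Lambda_{v,s}$ be independent linear forms on $K^s$. Then the solutions $\boldsymbol\xi\in\mathcal O_\Sigma^s$ of
$$\prod_{v\in\Sigma}\prod_i|\Lambda_{v,i}(\boldsymbol\xi)|_v<\exp\Big(-\epsilon\sum_i\operatorname{ht}\xi_i\Big)$$
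lie in finitely many proper subspaces of $K^s$.

**Unit equation theorem** (Evertse, van der Poorten–Schlickewei). For fixed $\gamma_i\in K^\times$, the equation $\sum\gamma_i\xi_i=1$ has only finitely many solutions with all $\xi_i\in\mathcal O_\Sigma^\times$ and no vanishing nonempty subsum.

**Lemma 5.** *Fix $c>0$ and $\gamma_1,\dots,\gamma_r\in K$ with $\gamma_1\ne0$. Let $Q>0$, $\beta\in\mathcal O_\Sigma$ and $u_1,\dots,u_r\in\mathcal O_\Sigma^\times$ depend on an index $\nu\in\mathbb N$, with $Q\to\infty$. Assume:*

1. *$\operatorname{ht}\beta\le cQ$, and $\operatorname{ht}u_j=O(Q)$ for all $j$;*
2. *$|u_1|\le e^{-(c+1)Q}$;*
3. *for $j\ne1$, the ratio $u_j/u_1$ is not constant on any infinite set of indices.*

*Then $|\beta-\sum_j\gamma_ju_j|\ge|u_1|\,e^{-(c+1)Q}$ for all large $\nu$.*

*Proof.* Suppose not, and keep only the indices where the conclusion fails. Choose a subspace of $K^{r+1}$ of least dimension that contains $(\beta,u_1,\dots,u_r)$ for infinitely many of these indices, and keep only those. Now any $K$-linear relation that holds infinitely often holds always. We regard $\beta,u_1,\dots,u_r$ as vectors in the $K$-vector space of sequences.

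*Step 1.* Let $\xi_1=u_1,\xi_2,\dots,\xi_s$ be linearly independent members of this list. Let $\Lambda$ be a linear form with nonzero first coefficient, and let $v\in\Sigma$ and $\epsilon>0$. We claim that for all large $\nu$,
$$|\Lambda(\boldsymbol\xi)|_v\ \prod_i\prod_{w\in\Sigma}|\xi_i|_w\ \ge\ |u_1|_v\,e^{-\epsilon Q}.\tag{7}$$

For $s=1$ this is clear. For $s\ge2$, apply the Subspace Theorem to the coordinate forms, replacing the first coordinate by $\Lambda$ at the place $v$ only. Each proper subspace contains $\boldsymbol\xi$ for only finitely many $\nu$, and all heights are $O(Q)$. This gives (7).

In the double product in (7), each unit contributes $1$. If $\beta$ occurs, it contributes at most $e^{cQ}$.

*Step 2.* The sequence $u_1$ is not in the span of $u_2,\dots,u_r$. Otherwise, take a shortest expression $u_1=\sum\gamma_j'u_j$ and divide by $u_1$. By minimality, no subsum vanishes infinitely often. The unit equation theorem then makes some $u_j/u_1$ constant infinitely often, contrary to hypothesis 3.

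Renumber so that $u_2,\dots,u_s$ is a basis of the span of $u_2,\dots,u_r$. Then $u_1,\dots,u_s$ are independent, and $\sum_j\gamma_ju_j$ is a combination of them with first coefficient $\gamma_1$.

*Step 3.* If $\beta$ is independent of $u_1,\dots,u_s$, apply (7) to $(u_1,\dots,u_s,\beta)$ and the form $\beta-\sum\gamma_ju_j$, at the given embedding and with $\epsilon=1$. This gives the conclusion of the lemma, a contradiction.

So $\beta=\sum_{j\le s}\gamma''_ju_j$ with constant coefficients. If $\gamma''_1\ne\gamma_1$, then (7) applied to $(u_1,\dots,u_s)$ gives the same contradiction.

Hence $\gamma_1''=\gamma_1\ne0$. Apply (7) to $(u_1,\dots,u_s)$ and the form representing $\beta$, at every $v\in\Sigma$. We get $|u_1|_v\le e^{\epsilon Q}|\beta|_v$ for all $v\in\Sigma$. Therefore
$$\operatorname{ht}u_1\le(c+\epsilon|\Sigma|)\,Q .$$
But hypothesis 2 gives $\operatorname{ht}u_1\ge(c+1)Q$. This is a contradiction for $\epsilon<1/|\Sigma|$. ∎

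### 4.2. Proof of Theorem 4

Put $b=-y$, so that $b\ne0,1$. Put
$$(\alpha_1,\dots,\alpha_6)=(x\lambda\zeta,\ x\lambda\zeta^{-1},\ x\lambda^{-1}\zeta,\ x\lambda^{-1}\zeta^{-1},\ x,\ -x).$$
By (1), there are nonzero algebraic numbers $c_j$ such that $f(x,y)=y\sigma$, where
$$\sigma=\sum_{j=1}^6c_j\sum_{n\ge1}\alpha_j^n\,b^{\lfloor n\theta\rfloor}.$$
Suppose that $\sigma$ is algebraic. Choose $K$ and $\Sigma$ so that $\sigma\in\mathcal O_\Sigma$ and so that $b$, $1-b^{-1}$, the $\alpha_j$ and the $c_j$ lie in $\mathcal O_\Sigma^\times$.

**Step 1: rational approximation.** Let $p/q$ run through the continued fraction convergents of $\theta$ that lie below $\theta$. Put
$$Q=(q\theta-p)^{-1}>q,\qquad z_j=\alpha_j^qb^p .$$
Fix $\rho$ with $\lambda xy^\theta<\rho<1$. After discarding finitely many convergents, we have
$$|\alpha_j^nb^m|\le\rho^n\qquad\text{whenever } n\ge1 \text{ and } p/q\le m/n\le\theta.\tag{8}$$
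In particular $|z_j|\le\rho^q$. Replacing $\theta$ by $p/q$ in $\sigma$ gives
$$\sigma_q=\sum_jc_j\sum_{n\ge1}\alpha_j^nb^{\lfloor np/q\rfloor}=\sum_j\frac{c_j}{1-z_j}\sum_{n=1}^q\alpha_j^nb^{\lfloor np/q\rfloor}.$$
Define
$$\beta=(1-b^{-1})^{-1}(\sigma-\sigma_q)\prod_{j=1}^6(1-z_j).$$
This is a signed sum of $O(q)$ monomials of degree $O(q)$ in a fixed finite set of $\Sigma$-integers. Estimating at each place of $\Sigma$ gives a constant $c>0$ such that
$$\beta\in\mathcal O_\Sigma,\qquad\operatorname{ht}\beta\le cq\le cQ.\tag{9}$$

**Step 2: expansion in units.** Telescoping gives
$$b^{\lfloor n\theta\rfloor}-b^{\lfloor np/q\rfloor}=(1-b^{-1})\sum_{np/q<m<n\theta}b^m .$$
So $\sigma-\sigma_q$ is a sum over the lattice points $(n,m)$ with $n\ge1$ and $np/q<m<n\theta$. It converges absolutely by (8).

Sort these points by the positive integer $l=mq-np$. Since $q(n\theta-m)=n/Q-l$, the condition $m<n\theta$ is equivalent to $n>lQ$. As $p$ and $q$ are coprime, the points with a given $l\ge1$ are exactly $(n_l,m_l)+k(q,p)$ for $k\ge0$, where
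$$lQ<n_l\le lQ+q,\qquad m_lq-n_lp=l,\qquad0<n_l\theta-m_l\le1/Q.\tag{10}$$
Summing the geometric series in $k$ and multiplying by $\prod_i(1-z_i)$, we obtain
$$\beta=\sum_{l\ge1}\ \sum_{j=1}^6\ \sum_{I\subseteq\{1,\dots,6\}\setminus\{j\}}(-1)^{|I|}c_j\,u_{l,j,I},\qquad u_{l,j,I}=\alpha_j^{n_l}b^{m_l}\prod_{i\in I}z_i.\tag{11}$$
Each $u_{l,j,I}$ is a $\Sigma$-unit of modulus at most $\rho^{lQ}$. For fixed $l$ its height is $O(Q)$.

Fix $l_0$ with $\rho^{l_0}\le e^{-(c+1)}$, and put $u=u_{l_0,1,\varnothing}$. There is a constant $c'$ such that
$$e^{-c'Q}\le|u|\le e^{-(c+1)Q}.\tag{12}$$

**Step 3: no other term is proportional to $u$.** Fix $(l,j,I)$, and suppose that $w=u_{l,j,I}/u$ is constant for infinitely many convergents. We show that $(l,j,I)=(l_0,1,\varnothing)$.

Let $(\eta_1,\dots,\eta_6)=(1,-1,1,-1,0,0)$, so that $\alpha_i/\overline{\alpha_i}=\zeta^{2\eta_i}$. Put $s=\sum_{i\in I}\eta_i$ and
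$$N=\eta_jn_l+sq-n_{l_0},\qquad N'=\eta_jm_l+sp-m_{l_0}.$$
Since $b$ is real, $w/\overline w=\zeta^{2N}$. As $\zeta$ is not a root of unity, $N$ is constant along these convergents.

By (10), $|N\theta-N'|\le4/Q$, which tends to $0$. Since $\theta$ is irrational, $N=N'=0$ eventually. Then
$$0=N'q-Np=\eta_jl-l_0 .$$
So $l=l_0$ and $j\in\{1,3\}$. Now $w=(\alpha_j/\alpha_1)^{n_l}\prod_{i\in I}z_i$. This is nonzero, and it tends to $0$ unless $j=1$ and $I=\varnothing$. The claim follows.

**Step 4: conclusion.** Fix $l_1\ge l_0$ with $\rho^{l_1}\le e^{-(c+c'+2)}$. Let $\beta'$ be the finite part of the sum (11) with $l\le l_1$.

By (9), (12) and Step 3, Lemma 5 applies with $u_1=u$. For large $q$ it gives
$$|\beta-\beta'|\ge|u|\,e^{-(c+1)Q}\ge e^{-(c+c'+1)Q}.$$
On the other hand, the tail of (11) gives
$$|\beta-\beta'|=O(\rho^{l_1Q})=O\big(e^{-(c+c'+2)Q}\big).$$
These bounds are incompatible as $Q\to\infty$. Hence $\sigma$ is transcendental. This proves Theorem 4 and completes the proof of Theorem A. ∎

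## 5. Proof of Theorem B

### 5.1. A product of spherical twists

**Lemma 6.** *The autoequivalence $\Phi^4[4]$ is a composite of $100$ spherical twists.*

*Proof.* The maps $\pi_1,\pi_2$ induce maps $A/\{\pm1\}\to E/\{\pm1\}=\mathbb P^1$, and hence two elliptic fibrations of $X$. The linearized bundle $L$ is the tensor product of the two pullbacks of $\mathcal O_{\mathbb P^1}(1)$.

The McKay equivalence is given by a correspondence over $A/\{\pm1\}$. By the projection formula, it commutes with tensoring by line bundles pulled back from this quotient. So $L\otimes-$ corresponds to $\mathcal O_X(D_1+D_2)\otimes-$, where $D_i$ is a fibre of the $i$-th fibration.

Take the fibres over the image of $o$. Each has the form $2C_0+C_1+C_2+C_3+C_4$. Here $C_0$ is the strict transform of $(\ker\pi_i)/\{\pm1\}$, and $C_1,\dots,C_4$ are exceptional curves. Thus $D_1+D_2$ is a sum of twelve smooth rational $(-2)$-curves, counted with multiplicity.

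For any such curve $C$, we have
$$\mathcal O_X(C)\otimes-\;\cong\;T_{\mathcal O_C(-1)}\circ T_{\mathcal O_C}$$
by [IU, Lemma 4.15]. So $L\otimes-$ is a composite of $24$ spherical twists.

Conjugates of spherical twists are spherical twists. Moving the four copies of $\mathcal F$ in $\Phi^4$ to the right therefore writes $\Phi^4$ as $T_{V_1}\cdots T_{V_{100}}\mathcal F^4$. Now use (3). ∎

### 5.2. The directed category

Let $V_1,\dots,V_m$ be spherical objects on $X$, and put $T=T_{V_1}\cdots T_{V_m}$. Let $\mathcal B$ be the dg category with objects $1,\dots,m$ and $\mathcal B(i,j)=\hom(V_i,V_j)$. Let $\mathcal A\subset\mathcal B$ be the directed subcategory, with
$$\mathcal A(i,j)=\mathcal B(i,j)\ \ (i<j),\qquad\mathcal A(i,i)=\mathbb C\cdot\mathrm{id},\qquad\mathcal A(i,j)=0\ \ (i>j).$$
The category $\mathcal A$ is proper. It is smooth because its normalized bar resolution is finite. The representable modules form a full exceptional collection in $\operatorname{Perf}\mathcal A$.

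An $\mathcal A$-module is perfect exactly when its total cohomology is finite-dimensional. The Serre functor is $\mathbb S=-\otimes^{\mathbf L}_{\mathcal A}\mathcal A^*$, where $\mathcal A^*(i,j)=\mathcal A(j,i)^*$. See [EL, §2] for both facts. Put $U=\mathbb S[-1]$.

**Lemma 7.** *For all $t$,*
$$h_t(U)\le\max\{2t,h_t(T)\},\qquad h_t(T)\le\max\{0,h_t(U)\}.$$

*Proof.* The dg functor $i\mapsto V_i$ extends to $F:\operatorname{Perf}\mathcal A\to D^b(X)$. Its right adjoint $R$ sends $Y$ to the module $i\mapsto\hom(V_i,Y)$.

Compute $FRY$ using the normalized bar resolution of $RY$. Since $\mathcal A$ is directed, the terms are indexed by chains $i_1<\dots<i_k$. The cone of the counit is then the bar complex in the proof of Lemma 1. So we have a triangle
$$FRY\to Y\to TY\to FRY[1].\tag{13}$$

Next, $RF=-\otimes^{\mathbf L}_{\mathcal A}\mathcal B$, and the unit is induced by $\mathcal A\subset\mathcal B$. Serre duality on $X$ gives $\mathcal B\simeq\mathcal B^*[-2]$ in the derived category of bimodules. Composing with $\mathcal B^*\to\mathcal A^*$ gives a morphism of $\mathcal A$-bimodules $\mathcal B\to\mathcal A^*[-2]$.

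Its restriction to $\mathcal A$ is zero. Indeed, the complex of derived bimodule maps $\mathcal A\to\mathcal A^*$ is dual to the Hochschild chain complex of $\mathcal A$. By directedness, the normalized Hochschild complex is $\mathbb C^m$ in degree $0$.

So the morphism factors through $\mathcal B/\mathcal A\to\mathcal A^*[-2]$. This map is a quasi-isomorphism at every pair $(i,j)$:

* for $i<j$, both sides vanish;
* for $i>j$, it is Serre duality;
* for $i=j$, it is the trace isomorphism $\operatorname{Hom}^2(V_i,V_i)\cong\mathbb C$.

Hence for $N\in\operatorname{Perf}\mathcal A$ we have a triangle
$$N\to RFN\to UN[-1]\to N[1].\tag{14}$$

The composite $FN\to FRFN\to FN$ is the identity. So $F$ applied to (14) splits, and the counit $FRFN\to FN$ is a split epimorphism with kernel $FUN[-1]$. By (13), $TFN\cong FUN$. Thus $T^nFN\cong FU^nN$ for all $n\ge0$.

Let $G$ and $G'$ be split generators of $D^b(X)$ and $\operatorname{Perf}\mathcal A$. Apply (14) to $N=U^nG'$, and apply $T^n$ to (13) with $Y=G$. Subadditivity of complexity gives
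$$\delta_t(G',U^{n+1}G')\le e^{2t}\,\delta_t(G',U^nG')+e^t\,\delta_t(G',RT^nFG'),$$
$$\delta_t(G,T^{n+1}G)\le\delta_t(G,T^nG)+e^t\,\delta_t(G,FU^nRG).$$
By the properties recalled in §2, the last terms are at most constant multiples of $\delta_t(G,T^nG)$ and $\delta_t(G',U^nG')$ respectively. Iterating the two inequalities gives the two bounds. ∎

### 5.3. Conclusion

By Lemma 6 we may take $m=100$ and $T=\Phi^4[4]$. Then $h_t(T)=4h_t(\Phi)+4t$.

By (6), $h_t(T)>0$ for all $t$. For $t\ge0$, (6) and $\theta<\frac12$ also give $h_t(T)>4(1-\theta)t\ge2t$. So $h_t(T)>\max\{0,2t\}$ for every $t$, and Lemma 7 forces $h_t(U)=h_t(T)$. Therefore
$$h_t(\mathbb S)=h_t(U)+t=4h_t(\Phi)+5t .$$
In particular $e^{h_0(\mathbb S)}=(e^{h_0(\Phi)})^4$ is transcendental by Theorem A.

The upper Serre dimension is
$$\lim_{n\to\infty}-\tfrac1n\min\{i:\operatorname{Hom}^i(G',\mathbb S^nG')\ne0\}.$$
It equals $\lim_{t\to+\infty}h_t(\mathbb S)/t$ by [EL, Proposition 6.13]; see also [FF, §2.1]. By (6), $h_t(\Phi)/t\to-\theta$ as $t\to+\infty$. So the upper Serre dimension is $5-4\theta$, which is transcendental. ∎
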